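# Spectral Sparsification of Hypergraphs in Every Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

A spectral sparsifier of a hypergraph preserves the energy of every assignment of real numbers to the vertices. Semidefinite relaxations use the energy of assignments of *vectors*. For graphs the two requirements are equivalent. We show that for hypergraphs they are not, and we determine the cost of the stronger one.

Our first result is that every weighted hypergraph with $n$ vertices and hyperedges of size at most $r$ has a reweighted subhypergraph with $n\min\{k,\log r\}\,\epsilon^{-2}\log^{O(1)}(2/\epsilon)$ hyperedges that preserves, within $1\pm\epsilon$, the energy of every assignment of vectors in $\mathbb R^k$. The published bounds cover $k=1$, and all of them contain a factor $\log n$.

We prove a lower bound of $\Omega(n\min\{k,\log r\}\,\epsilon^{-2})$. For small fixed $\epsilon$, the optimal size is therefore $\Theta(n)$ for numbers and $\Theta(n\log r)$ for vectors of unrestricted dimension.

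Finally, when squares are replaced by $p$-th powers with $p>2$, our bounds match in all four parameters: the optimal size is $\Theta_p(n\min\{k,\log r\}\,\epsilon^{-p})$.

## 1 Introduction

Many algorithms on graphs and hypergraphs can be run on a small reweighted subset of the edges, provided that this subset preserves the objective. We study how small the subset can be when the objective is the energy of an embedding of the vertices in Euclidean space.

**Graphs.** A spectral sparsifier [ST11] preserves $\sum_{uv}w_{uv}(x_u-x_v)^2$ for every $x\in\mathbb R^V$, and $O(n/\epsilon^2)$ edges suffice [BSS12]. Summing over coordinates shows that it also preserves $\sum_{uv}w_{uv}\|x_u-x_v\|^2$ for every $x:V\to\mathbb R^k$. Dimension thus plays no role for graphs.

**Hypergraphs.** Let $G=(V,E,w)$ be a hypergraph with positive weights, $n$ vertices and rank (largest hyperedge size) at most $r$, where $r\ge2$. For $x:V\to\mathbb R^k$, put
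$$\operatorname{diam}_e(x)=\max_{u,v\in e}\|x_u-x_v\|,\qquad Q_{G,p}(x)=\sum_{e\in E}w_e\operatorname{diam}_e(x)^p,$$
where $\|\cdot\|$ is the Euclidean norm. A *$(p,k,\epsilon)$-sparsifier* is a reweighted subhypergraph $\widetilde G$ such that
$$Q_{\widetilde G,p}(x)=(1\pm\epsilon)\,Q_{G,p}(x)\qquad\text{for all }x:V\to\mathbb R^k .$$
Its *size* is its number of hyperedges.

The case $p=2$, $k=1$ is the spectral sparsifier of Soma and Yoshida [SY19]. Kapralov, Krauthgamer, Tardos and Yoshida [KKTY21a] constructed one of size $nr(\epsilon^{-1}\log n)^{O(1)}$. For unrestricted $k$, the function $Q_{G,2}$ is the objective in the semidefinite relaxations of hypergraph expansion and of the hypergraph spectral gap [LM16, CLTZ18]. A maximum does not commute with a sum over coordinates, so the scalar guarantee does not carry over to this objective.

### 1.1 Results

**Spectral sparsification in every dimension.** Our first theorem strengthens the guarantee of [KKTY21a] from numbers to vectors. It also replaces their factor $r$ by $\min\{k,\log r\}$ and removes every factor of $\log n$.

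**Theorem 1.1.** *Let $k\ge1$ and $0<\epsilon\le1/2$. Every weighted hypergraph has a $(2,k,\epsilon)$-sparsifier of size*
$$O\big(nk\,\epsilon^{-2}\log^2(2/\epsilon)\big)\ \text{ if }k\le\log r,\qquad O\big(n\log r\cdot\epsilon^{-2}\log^6(2/\epsilon)\big)\ \text{ if }k>\log r .$$

**Lower bound.** Both the factor $k$ and the factor $\log r$ are necessary.

**Theorem 1.2.** *Let $p\ge2$, $k\ge1$, $r\ge2$, $0<\epsilon\le2^{-p-4}$ and $n\ge r\epsilon^{-p}$. There is an unweighted hypergraph on $n$ vertices, of rank at most $r$, all of whose $(p,k,\epsilon)$-sparsifiers have size $\Omega_p(n\min\{k,\log r\}\,\epsilon^{-p})$.*

In particular, at a fixed accuracy, some hypergraphs need $\Omega(n\log n)$ hyperedges for vectors, although $O(n)$ always suffice for numbers.

**Higher powers.** For $p>2$ the lower bound is attained.

**Theorem 1.3.** *Let $p>2$, $k\ge1$ and $0<\epsilon\le1/2$. Every weighted hypergraph has a $(p,k,\epsilon)$-sparsifier of size $O_p(n\min\{k,\log r\}\,\epsilon^{-p})$.*

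Any $n$ points lie in a space of dimension $n$, so a sparsifier for $k=n$ works in all dimensions at once. It also works for all exponents $0<p'\le p$. Indeed, on a finite set of points, $\|a-b\|^{p'/p}$ is again a Euclidean distance [Sch38]. The sparsifier of Theorem 1.3 for $k=n$ is therefore also a spectral sparsifier.

**Table 1.** Sizes of hypergraph sparsifiers. Here $\widetilde O$ hides powers of $\log n$.

| exponent | dimension | size | reference |
|---|---|---|---|
| $2$ | $1$ | $\widetilde O(n^3\epsilon^{-2})$ | [SY19] |
| $2$ | $1$ | $\widetilde O(nr^3\epsilon^{-2})$ | [BST19] |
| $2$ | $1$ | $nr(\epsilon^{-1}\log n)^{O(1)}$ | [KKTY21a] |
| $2$ | $1$ | $O(n\epsilon^{-4}\log^3n)$ | [KKTY21b] |
| $2$ | $1$ | $O(n\epsilon^{-2}\log n\log r)$ | [Lee23, JLS23] |
| $2$ | $1$ | $O(n\epsilon^{-2}\log n)$ | preprint [LZ26] |
| $2$ | $k$ | $n\min\{k,\log r\}\epsilon^{-2}\log^{O(1)}(2/\epsilon)$ | Theorem 1.1 |
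| $p>2$ | $k$ | $\Theta_p(n\min\{k,\log r\}\epsilon^{-p})$ | Theorems 1.2, 1.3 |

### 1.2 Related Work

The earlier results in Table 1 use random sampling. Lee [Lee23] asked whether the factor $\log r$ is needed. The preprint of Liu and Zhang [LZ26] states a bound without it and asks about linear size. Theorems 1.1 and 1.2 show that $\log r$ can be removed for numbers but not for vectors. General results on sums of norms [JLLS23] can be applied to vector assignments in dimension $nk$, but they lose powers of $\log n$. Naor [Nao12] asked whether graphs have linear-size sparsifiers for $p>2$, which is the case $r=2$ of Theorem 1.3.

Reis and Rothvoss [RR20, RR26] obtained linear-size $\ell_2$ and $\ell_1$ sparsifiers by iterated partial coloring, and we use the same outer loop. Maximizing the correlation with a random vector to find a partial coloring is due to Eldan and Singh [ES18]. Our penalized form of it is close to that of Vaughn [Vau26].

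Our encoding borrows from precision sampling [AKO11], Count-Sketch [CCF04], metric compression by net trees [IW17] and multilevel Monte Carlo [Gil08]. As in [KKTY21a], small entries are rounded to zero at a scale-dependent threshold. The extremal argument in Section 5 follows Komlós and Szemerédi [KS96].

### 1.3 Discussion

Two gaps remain. First, for $p=2$ we expect the answer to be $\Theta(n\min\{k,\log r\}\epsilon^{-2})$, and we miss it by a power of $\log(2/\epsilon)$. The loss arises because all scales contribute equally to our chaining sum at this exponent. For $k=1$, our bound beats $n\epsilon^{-2}\log n$ only when $\log(1/\epsilon)=o(\sqrt{\log n})$.

Second, our upper bounds are existence results. Unlike [KKTY21a], we do not give a polynomial-time algorithm.

## 2 Preliminaries

Fix $p\ge2$. Positive constants $C,c$ depend only on $p$ and may change from line to line. Logarithms are in base two. We discard hyperedges with only one vertex, and we often write $x(v)$ for $x_v$.

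Put $\kappa=\min\{k,\log r\}$. For arguments in $(0,1]$, define $\Gamma$ and $\Lambda$ as follows.

| case | $\Gamma(\eta)$ | $\Lambda(\gamma)$ |
|---|---|---|
| $p>2$ | $\eta^{-p}$ | $1$ |
| $p=2$, $k\le\log r$ | $\eta^{-2}\log^2(2/\eta)$ | $1$ |
| $p=2$, $k>\log r$ | $\eta^{-2}\log^6(2/\eta)$ | $\log^4(2/\gamma)$ |

Theorems 1.1 and 1.3 claim size $C\kappa n\Gamma(\epsilon)$. Note that $\Gamma(\eta/2)\le C\Gamma(\eta)$.

### 2.1 Mixtures and Hierarchies

A *mixture* is a finite measure $\mu$ on the maps $V\to\mathbb R^k$ that has finite $p$-th moment. Put $a_e(\mu)=\int\operatorname{diam}_e(x)^p\,d\mu(x)$.

**Definition 2.1.** A set $S$ of hyperedges with *lengths* $\ell_e>0$ is *$\eta$-shattered* if for every $\sigma\in\{\pm1\}^S$ there are mixtures $\mu,\mu'$ such that, for all $e\in S$,
$$a_e(\mu),\,a_e(\mu')\le\ell_e^p\qquad\text{and}\qquad\sigma_e\big(a_e(\mu)-a_e(\mu')\big)\ge\eta\,\ell_e^p .$$

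**Definition 2.2.** A *hierarchy* for a set $E$ of hyperedges gives each vertex $v$ covered by $E$ a sequence $(v_l)_{l\in\mathbb Z}$ in $V$ with three properties:

- $v_l=v$ for all small enough $l$;
- $v_l$ is one common root for all large enough $l$;
- $u_l=v_l$ implies $u_{l+1}=v_{l+1}$.

If $v_l\ne v_{l+1}$, the triple $f=(l,v_l,v_{l+1})$ is a *link of level $l$* on the *path* of $v$, and we put $\nabla_fx=x(v_l)-x(v_{l+1})$. If there are $N_l$ links of level $l$, the *weight* of the hierarchy is
$$h=\sum_{l<0}2^{l/2}N_l+\sum_{l\ge0}2^{9pl}N_l .$$
A mixture is *$C_0$-tame* if $a_e(\mu)\le C_0$ for all $e\in E$, and $\int\|\nabla_fx\|^p\,d\mu\le C_02^{lp}$ for every link $f$ of level $l$.

### 2.2 Messages

A *message* is a random element $W$ of a countable set. It has *cost* at most $H$ if $\mathbb E\ln(1/\nu(W))\le H$ for a subprobability distribution $\nu$ that does not depend on the mixture being encoded. Costs add under concatenation. The cost bounds the entropy in nats, even when the mixture is itself random.

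Taking $\nu$ geometric with mean $q$ shows that a nonnegative integer with mean at most $q$ has cost at most
$$q+q\ln(1+1/q).\tag{1}$$

## 3 Technical Overview

### 3.1 From Sparsification to Shattering

A convex program either deletes a constant fraction of the hyperedges at small error, or shows that a constant fraction of them is shattered. It therefore suffices to bound the size of a shattered set. Subsets of shattered sets are shattered, so we may pass to any dense piece. We find one in which all lengths are comparable and balls grow polynomially with a large exponent. Such a piece has a hierarchy of small weight.

### 3.2 Encoding a Mixture

If $m$ hyperedges are shattered, then a mixture carries information about $m$ random signs. We show that little information is available.

We sample rescaled maps from the mixture by a Poisson process. The largest diameter of $e$ among the samples then has a distribution determined by $a_e(\mu)$. To know this diameter within $\gamma$, we need only the increments along links that exceed roughly $\gamma$, and there are about $h\gamma^{-p}$ of them.

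Saying which sample an increment belongs to could cost $\log n$ bits. We use short random labels instead, and lengthen them at higher levels, where links are scarce. The decoder works downward from the root and discards small partial sums. Vertices affected by label collisions are flagged and ignored. This is harmless unless one of the two vertices attaining the diameter is flagged, so the rank does not enter.

Each increment costs $O(k)$ bits. To replace $k$ by $\log r$, we use a chain of random projections. The small corrections that come from high dimensions can be computed from coarse sketches, which are cheap.

### 3.3 Lower Bounds

Surround a vertex with $2^M$ reference vertices in well-separated directions. By moving a distance $\gamma$ in one of these directions, it can adjust $M$ hyperedges independently. The move adds only $\gamma^p$ to the energy of each other hyperedge through the vertex. One vertex can therefore serve $\gamma^{-p}$ such gadgets.

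## 4 Hypergraphs with a Hierarchy

This section proves the following theorem.

**Theorem 4.1.** *Let $E$ be a nonempty set of $m$ hyperedges of size at most $r$, with a hierarchy of weight $h$, and let $0<\eta\le1$. Suppose that for every $\sigma\in\{\pm1\}^E$ there are $1$-tame mixtures $\mu_\sigma,\mu'_\sigma$ with $\sigma_e(a_e(\mu_\sigma)-a_e(\mu'_\sigma))\ge\eta$ for all $e\in E$. Then $m\le Ch\kappa\Gamma(\eta)$.*

Section 4.1 defines the quantity that we encode and states the main claim. Section 4.2 deduces the theorem from it, and Sections 4.3 and 4.4 prove the claim.

### 4.1 Construction

Let $K$ be the power of four with $k\le K<4k$. Regard the maps as taking values in $\mathbb R^K$, and average each mixture over all orthogonal transformations of $\mathbb R^K$. This changes neither $a_e$ nor tameness, so we may assume that the mixtures are rotation invariant.

Given $\mu$, let $\Pi$ be the Poisson process on triples $(x,\alpha,\text{label})$ whose intensity is the product of $\mu$, the measure $p\alpha^{-p-1}d\alpha$ on $(0,\infty)$, and Lebesgue measure on $[0,1)$. We call $y=\alpha x$ a *point*, and say that it lies in an interval if its label does. For a seminorm $\psi$ and an interval $J\subseteq[0,1)$, the number of points in $J$ with $\psi(y)>t$ is Poisson with mean
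$$|J|\,t^{-p}\int\psi(x)^p\,d\mu(x).\tag{2}$$

Let $\phi(t)$ be the point of $[1,2]$ nearest to $t$, and define
$$T_e=\phi\Big(\sup_{y\in\Pi}\operatorname{diam}_e(y)\Big).$$
By (2),
$$\mathbb ET_e=1+\int_1^2\big(1-e^{-a_e(\mu)t^{-p}}\big)\,dt.\tag{3}$$
As a function of $a_e(\mu)\in[0,1]$, this has derivative at least $2^{-p}/e$.

The encoder and decoder share public randomness, independent of everything else.

**Claim 4.2.** *Let $\mu$ be $1$-tame and rotation invariant, and let $0<\gamma,\delta\le1/2$. From $\Pi$ and the public randomness one can compute a message of cost at most*
$$Ch\kappa\,\Lambda(\gamma)\,\gamma^{-p}\log(2/\delta).$$
*From this message, a decoder that does not know $\mu$ obtains estimates $\widehat T_e$ with $\mathbb P[|\widehat T_e-T_e|>\gamma]\le\delta$ for each $e\in E$.*

### 4.2 Correctness

*Proof of Theorem 4.1.* We first obtain a bound on the mean squared error. Fix an integer $q\ge1$. For $s=1,\dots,q$, apply Claim 4.2 to the same $\Pi$ with $\gamma=2^{-s}$ and $\delta=8^{s-q-1}$. The total cost is at most
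$$Ch\kappa\sum_{s\le q}\Lambda(2^{-s})\,2^{ps}(q-s+1)\le H_q:=Ch\kappa\,\Lambda(2^{-q})\,2^{pq}.$$

For each $e$, take the interval of radius $2^{-s}$ around the $s$-th estimate. Intersect $[1,2]$ with these intervals in order, for as long as the intersection stays nonempty. Let $F_{q,e}$ be the midpoint of the result. If the first $s\ge0$ intervals contain $T_e$, then $|F_{q,e}-T_e|\le2^{1-s}$. Hence
$$\mathbb E(F_{q,e}-T_e)^2\le4^{1-q}+\sum_{s=1}^q8^{s-q-1}4^{2-s}\le8\cdot4^{-q}.$$
With $F_{0,e}=1$, this bound also holds for $q=0$.

Now choose $\sigma$ uniformly and build $\Pi$ from $\mu_\sigma$. The vector $F_q-F_{q-1}$ is determined by the public randomness and messages of total cost at most $2H_q$. Its expected squared norm is at most $Cm4^{-q}$. Apply Lemma A.1 to each difference and Cauchy–Schwarz to $T-F_Q$. Since $\mathbb E\langle\sigma,F_0\rangle=0$, for every $Q\ge1$ we get
$$|\mathbb E\langle\sigma,T\rangle|\le Cm2^{-Q}+C\sum_{q=1}^Q2^{-q}\sqrt{mH_q}.$$

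The same bound holds for the vector $T'$ built from $\mu'_\sigma$. On the other hand, (3) and the hypothesis give $\mathbb E\langle\sigma,T-T'\rangle\ge c\eta m$. Choose $2^{-Q}$ to be a sufficiently small constant multiple of $\eta$. Then
$$\eta\le C\sqrt{\frac{h\kappa}{m}}\;\sum_{q=1}^Q2^{q(p/2-1)}\sqrt{\Lambda(2^{-q})}.$$
For $p>2$ the sum is at most $C\eta^{1-p/2}$. For $p=2$ it is at most $CQ$ if $k\le\log r$, and at most $CQ^3$ otherwise. In each case, rearranging gives $m\le Ch\kappa\Gamma(\eta)$. ∎

### 4.3 The Sketch

The next lemma is the main tool in the proof of Claim 4.2. We apply it only with $C_0$ depending on $p$ alone.

**Lemma 4.3.** *Let $\Pi$ be built from a $C_0$-tame mixture with values in $\mathbb R^{k'}$. Let $t>0$, and let $B\ge1$ be a power of two with $\lambda:=t^{-p}/B\le1$. Divide $[0,1)$ into $B$ equal intervals, called buckets.*

*One can define when a bucket is clean for a vertex or for a hyperedge, and a message of cost at most*
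$$Ch\,t^{-p}\big(k'+\log(2/\lambda)\big).$$
*The message reveals which buckets are clean for which vertices, and it determines vectors $R(b,u,v)\in\mathbb R^{k'}$, with the following properties.*

1. *Let $u,v\in e$, and let $b$ be clean for $e$, $u$ and $v$. Let $y$ be a point of $b$ or the zero map, and suppose that every other point of $b$ has $\operatorname{diam}_e\le t$. Then $\|R(b,u,v)-(y(u)-y(v))\|\le204t$.*
2. *A fixed bucket is clean for a fixed $e$ with probability at least $1-C\lambda^2$. In that case it contains at most one point with $\operatorname{diam}_e>t$.*
3. *Fix $e,u,v$, and add an arbitrary fixed point to $\Pi$. With probability at least $1-C\lambda$, its bucket is clean for $e$, $u$ and $v$, and every other point of that bucket has $\operatorname{diam}_e\le t$.*

*Proof.* For $j\ge0$, put $t_j=200^{-j}t$ and $s_j=(2^j/t_j)^p=400^{pj}t^{-p}$. Let $M$ be the least power of two with $M\ge2\cdot400^{2p}$. Divide $[0,1)$ into $B_j=BM^j$ equal intervals, called *$j$-cells*. The cells are nested, and the $0$-cells are the buckets.

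**Heavy points and clean buckets.** A point $y$ is *$j$-heavy*

- at a link $f$ of level $l\le j$, if $\|\nabla_fy\|>2^{(l-j)/2}t_j$;
- at a vertex $v$, if it is $j$-heavy at some link of level at most $j$ on the path of $v$;
- at a hyperedge $e$, if $\operatorname{diam}_e(y)>t_j$.

A $j$-heavy point is also $(j+1)$-heavy. By (2), tameness and $p\ge2$, the expected number of $j$-heavy points is at most $C_02^{l-j}s_j$ at a link of level $l$. It is at most $2C_0s_j$ at a vertex or a hyperedge.

A bucket is *clean* for a vertex or hyperedge if, for every $j\ge0$, none of its $j$-cells contains two points that are $j$-heavy there. The probability that this fails is at most
$$\sum_{j\ge0}M^j(2C_0s_j/B_j)^2\le C\lambda^2 .$$
For a fixed label, the probability that for some $j$ its $j$-cell contains a point of $\Pi$ that is $j$-heavy there is at most $\sum_j2C_0s_j/B_j\le C\lambda$. These two bounds prove properties 2 and 3.

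**The message.** For each link $f$, of level $l$, put $j=\max\{l,0\}$ and $\tau=2^{(l-j)/2}t_j$. We send two things.

- For each $j$-cell, we send the list of vectors $\nabla_fy$ over the points $y$ of the cell that are $j$-heavy at $f$. Each vector is rounded to the nearest point of a fixed maximal $\tau$-separated subset of $\mathbb R^{k'}$.
- For each bucket, we send a flag. It is raised if, for some $j'\ge j$, a $j'$-cell of the bucket contains two distinct points, one $j'$-heavy at $f$ and the other $j'$-heavy at $f$ or at a link above $f$.

The links above $f$ are determined by $f$. A bucket is clean for $v$ exactly when none of its flags on the path of $v$ is raised.

**The cost.** Put $s_f=2^{l-j}s_j$. Each of the $B_j$ list lengths has mean at most $C_0s_f/B_j$. By (1), the lengths together cost at most $Cs_f(\log(2/\lambda)+|l|)$.

By a volume argument, at most $(2A+1)^{k'}$ net points have norm at most $A\tau$. Grouping net points by dyadic norm, we can encode the rounding of $z$ at cost $Ck'\log(2+\|z\|/\tau)$. By (2), the expected number of points with $\|\nabla_fy\|>A\tau$ is at most $C_0A^{-p}s_f$. The list entries therefore cost at most $Ck's_f$.

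Each of the $B$ flags is raised with probability at most
$$\sum_{j'\ge j}M^{j'}\cdot\frac{C_02^{l-j'}s_{j'}}{B_{j'}}\cdot\frac{2C_0s_{j'}}{B_{j'}}\le C\lambda^22^{l-j}\le C\lambda2^{l-j}.$$
By (1), the flags also cost at most $Cs_f(\log(2/\lambda)+|l|)$.

Finally, $s_f=2^lt^{-p}$ for $l<0$, and $s_f=400^{pl}t^{-p}$ for $l\ge0$. Since $400<2^9$, summing over all links gives the stated cost.

**The decoder.** Write $v^{(0)}=v$, and $v^{(j)}=v_j$ for $j\ge1$. For a $j$-cell $J$, let $z_j(v,J)$ be the sum of the vectors sent for $J$ at the level-$j$ link of $v$, or zero if there is no such link. For $j=0$, sum instead over all links of $v$ of level at most $0$.

A point $y\in J$ contributes to $z_j(v,J)$ only if it is $j$-heavy at $v$. Since $\sum_{l\le0}2^{l/2}<4$, its contribution, whether zero or not, is within $4t_j$ of $y(v^{(j)})-y(v^{(j+1)})$.

Fix $u,v$, and choose $j^*\ge1$ at which all paths have reached the root. Put $R_{j^*}=0$. For $j=j^*-1,\dots,0$ and each $j$-cell $J$, define
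$$R_j(J)=z_j(u,J)-z_j(v,J)+\sum_{J'\subset J}R_{j+1}(J')\,\mathbf 1\big[\|R_{j+1}(J')\|>28t_j\big],$$
where $J'$ ranges over $(j+1)$-cells. The output is $R(b,u,v)=R_0(b)$.

**Proof of property 1.** Let $S_j$ be the set of points of $b$ that are $j$-heavy at $e$, $u$ or $v$. Then $S_j\subseteq S_{j+1}$. By cleanness, each $j$-cell contains at most three points of $S_j$.

Put $\Delta_j(y')=y'(u^{(j)})-y'(v^{(j)})$. Suppose that $y'\in b\setminus S_j$. Then $y'$ changes by at most $4t_j$ from $u$ to $u^{(j+1)}$, and likewise for $v$. Also $\|y'(u)-y'(v)\|\le t_j$. Hence
$$\|\Delta_{j+1}(y')\|\le9t_j.\tag{4}$$

We show by downward induction that every $j$-cell $J\subseteq b$ satisfies
$$\Big\|R_j(J)-\sum_{y'\in J\cap S_j}\Delta_j(y')\Big\|\le200t_j.\tag{5}$$
For $j=j^*$, both terms vanish.

For the inductive step, consider a $(j+1)$-cell $J'\subset J$. It has at most three points of $S_{j+1}\setminus S_j$. By induction and (4), $R_{j+1}(J')$ is within $200t_{j+1}+27t_j=28t_j$ of $\sum_{y'\in J'\cap S_j}\Delta_{j+1}(y')$.

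If $J'\cap S_j$ is empty, the term for $J'$ is discarded and causes no error. Otherwise it causes error at most $56t_j$, and there are at most three such cells.

Moreover, $z_j(u,J)-z_j(v,J)$ is within $3\cdot2\cdot4t_j$ of $\sum_{y'\in J\cap S_j}(\Delta_j(y')-\Delta_{j+1}(y'))$. The total error is at most $168t_j+24t_j<200t_j$, which proves (5).

Now take $j=0$. At most three points of $S_0$ differ from $y$, and each has $\|\Delta_0\|\le t$. If $y\notin S_0$, then $\|\Delta_0(y)\|\le t$ too. So (5) gives property 1. ∎

### 4.4 Proof of Claim 4.2

It suffices to achieve error $C\gamma$ and failure probability $C\delta$, assuming $\gamma\le10^{-3}$. The claim follows by dividing $\gamma$ and $\delta$ by constants.

**Projections.** Let $k^*$ be the least power of four with $k^*\ge C_1\log(r/\delta)$, where $C_1\ge4$ is a large constant. Put $k_0=\min\{K,k^*\}$ and $k_i=4^ik_0$, and define $i^*$ by $k_{i^*}=K$. Then $k_0\le C\kappa\log(2/\delta)$. If $k\le\log r$, then $i^*=0$ and no projections occur.

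The public randomness consists of independent maps $P_i:\mathbb R^{k_i}\to\mathbb R^{k_{i-1}}$ for $1\le i\le i^*$. Each is twice the first $k_{i-1}$ rows of a uniformly random orthogonal matrix. Put $y^i=P_{i+1}\cdots P_{i^*}y$, so that $y^{i^*}=y$. Let $\Pi^i$ consist of the points $y^i$ with their labels.

Condition on the $P_i$. Then $\Pi^i$ is the process built from the image of $\mu$. This image is $C$-tame. This is trivial if $i^*=0$. Otherwise $k_i\ge\log r$, and by rotation invariance we may treat the projection as uniformly random. Integrating the tail bound of Lemma A.2, with a union bound over at most $r^2$ pairs, then gives tameness.

Put $\xi_i=2^{-i}\sqrt{i+1}/30$, so that $\sum_{i\ge1}\xi_i<0.1$. By Lemma A.2 and the choice of $C_1$, the following holds for any fixed subspace of dimension at most two:
$$P_i\text{ preserves all norms in it within }1\pm\xi_i,\text{ except with probability }\delta2^{-i}/r^2.\tag{6}$$

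**The message.** Set
$$I=\min\{i^*,\lceil2\log(2/\gamma)\rceil\},\qquad\beta=\tfrac12+\tfrac1p,\qquad Z=1+\sum_{i=1}^I\xi_i2^{\beta i},\qquad\gamma_i=\gamma2^{\beta i}/Z .$$
Let $B$ be the least power of two with $B\ge\gamma_0^{-p}/\delta$. We send $I+2$ messages from Lemma 4.3, all with the same $B$ buckets:

- a *coarse* sketch of $\Pi^0$ with $t=10^{-3}$ and output $R^{\mathrm c}$;
- for $0\le i\le I$, a *fine* sketch of $\Pi^i$ with $t=\gamma_i$ and output $R^i$.

In the coarse sketch, $\lambda=10^{3p}/B\le\delta$. In the $i$-th fine sketch, $\lambda$ is within a factor two of $\delta2^{-\beta pi}$. The $i$-th fine sketch thus costs at most $Ch\gamma_i^{-p}4^i\kappa\log(2/\delta)$. The coarse sketch costs at most $Ch(k_0+\log B)$, which is within a constant factor of the bound for $i=0$. The total is at most
$$Ch\kappa\gamma^{-p}\log(2/\delta)\cdot Z^p\sum_{i=0}^I2^{(2-\beta p)i}.$$
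If $p>2$, then $\beta<1$ and $\beta p>2$, so the last factor is bounded. If $p=2$, then $Z\le C(I+1)^{3/2}$, and the last factor is at most $C(I+1)^4$. In every case it is at most $C\Lambda(\gamma)$.

**The decoder.** Fix $e$. A bucket $b$ is *listed* if there are $u,v\in e$ such that $b$ is clean for both in the coarse sketch and $\|R^{\mathrm c}(b,u,v)\|\ge1/2$.

A pair $u,v\in e$ is *usable* for $b$ if $b$ is clean for both vertices in every fine sketch. For such a pair, put
$$N(b,u,v)=\|R^0(b,u,v)\|+\sum_{i=1}^I\big(\|R^i(b,u,v)\|-\|P_iR^i(b,u,v)\|\big).$$
Let $\widehat T_e$ be $\phi$ of the maximum of $N(b,u,v)$ over listed buckets and their usable pairs. An empty maximum is zero.

**Good events.** Call a point $y\in\Pi$ *long* if $\operatorname{diam}_e(y)\ge1/8$. For each long point, fix a pair $u_y,v_y\in e$ attaining its diameter, chosen as a function of $y$. Each of the following events fails with probability at most $C\delta$.

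*(a) Every bucket is clean for $e$ in the coarse sketch.* By property 2, the failure probability is at most $CB\cdot B^{-2}\le C\delta$.

*(b) Every point with $\operatorname{diam}_e(y^0)\ge1/4$ is long.* This is trivial if $i^*=0$. Otherwise the expected number of exceptions is at most
$$4^p\int\mathbb E\Big[\operatorname{diam}_e(x^0)^p\,\mathbf 1\big[\operatorname{diam}_e(x^0)>2\operatorname{diam}_e(x)\big]\Big]\,d\mu(x).$$
This is at most $C\delta$ by Lemma A.2, since $k_0\ge C_1\log(r/\delta)$.

*(c) For every long point $y$ and in every sketch, the bucket of $y$ is clean for $e$, $u_y$ and $v_y$, and the other points of this bucket have $\operatorname{diam}_e$ at most that sketch's $t$.* The expected number of long points is at most $8^p$. Condition on the $P_i$, and apply the Mecke equation (Theorem A.3) and property 3. The values of $\lambda$ in all the sketches sum to at most $C\delta$.

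*(d) For every long point $y$, with bucket $b$, all $u,v\in e$ and all $1\le i\le i^*$, the map $P_i$ preserves norms within $1\pm\xi_i$ on the span of $y^i(u)-y^i(v)$ and $R^i(b,u,v)$.* The second vector is omitted when $i>I$. This span depends only on $\Pi$ and $P_{i+1},\dots,P_{i^*}$, so it is independent of $P_i$. Apply the Mecke equation, (6), and a union bound over $i$ and the pairs.

**Accuracy.** Assume (a)–(d). By (a) and properties 1 and 2, a listed bucket contains a point with $\operatorname{diam}_e(y^0)\ge1/2-0.204>1/4$. By (b), this point is long.

Conversely, suppose that $\operatorname{diam}_e(y)\ge1$. By (d), $\|y^0(u_y)-y^0(v_y)\|\ge0.9$. By (c) and property 1, the bucket of $y$ is listed.

Now let $y$ be long, with bucket $b$, and let $u,v$ be a usable pair. Put $d_i=y^i(u)-y^i(v)$. Since $P_id_i=d_{i-1}$,
$$\|d_I\|=\|d_0\|+\sum_{i=1}^I\big(\|d_i\|-\|P_id_i\|\big).$$
By (c) and property 1, $\|R^i(b,u,v)-d_i\|\le204\gamma_i$. By (d) and Lemma A.4,
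$$\big|N(b,u,v)-\|d_I\|\big|\le204\gamma_0+\sum_{i=1}^I8\xi_i\cdot204\gamma_i\le C\gamma .$$
Also $\sum_{I<i\le i^*}\xi_i\le C\gamma$, so (d) gives $\|d_I\|=(1\pm C\gamma)\|y(u)-y(v)\|$.

The pair $u_y,v_y$ is usable by (c). The maximum of $N(b,u,v)$ over usable pairs is therefore $(1\pm C\gamma)\operatorname{diam}_e(y)\pm C\gamma$. Every listed bucket contains a long point, and every point of diameter at least $1$ lies in a listed bucket. Applying $\phi$ gives $|\widehat T_e-T_e|\le C\gamma$. ∎

## 5 Finding a Hierarchy

Given hyperedges with lengths, join every two vertices of each $e$ by an edge of length $\ell_e$. Let $\rho$ be the resulting shortest-path distance.

**Lemma 5.1.** *Let $S$ be a nonempty set of hyperedges with lengths on $n$ vertices, and let $D=|S|/n$. There are a nonempty $E'\subseteq S$, a number $L>0$, and a hierarchy for $E'$ such that*

1. *$L/20<\ell_e\le L/10$ for all $e\in E'$;*
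2. *$\rho(v_l,v_{l+1})\le2^lL$ for all $v$ and $l$;*
3. *the weight of the hierarchy is at most $C|E'|/D$.*

*Proof.* Passing to a connected component of largest density, we may assume that $\rho$ is finite and $|S|\ge Dn$.

**Choosing a scale.** Let $Z_q=V$ for all sufficiently negative integers $q$. Let $Z_{q+1}$ be a maximal subset of $Z_q$ with pairwise distances greater than $2^{q+1}$. Give each element of $Z_q$ a parent in $Z_{q+1}$ within distance $2^{q+1}$, namely itself if it belongs to $Z_{q+1}$. The ancestor $\pi_q(v)\in Z_q$ of $v$ satisfies $\rho(v,\pi_q(v))\le2^{q+1}$. The numbers $n_q=|Z_q\setminus Z_{q+1}|$ sum to $n-1$.

Put $S_q=\{e\in S:2^{q-1}<\ell_e\le2^q\}$. For $e\in S_q$, the set $\pi_q(e)$ has diameter at most $5\cdot2^q$. Call $s\in Z_q$ *active* if another element of $Z_q$ lies within $5\cdot2^q$ of it.

The elements of $Z_{q+4}$ are more than $16\cdot2^q$ apart. The active ones among them therefore have distinct nearby elements in $Z_q\setminus Z_{q+4}$. So there are at most $2(n_q+\dots+n_{q+3})$ active elements. For $s\in Z_q$, define
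$$\omega_q(s)=\mathbf 1[s\text{ is active}]+\sum_{l<0}2^{l/2}\,\big|\{u\in Z_{q+l}\setminus Z_{q+l+1}:\pi_q(u)=s\}\big|,$$
and extend $\omega_q$ additively to sets. Then $\sum_q\omega_q(Z_q)\le11n$. Hence some $q$ has $S_q\ne\emptyset$ and $|S_q|\ge(D/11)\,\omega_q(Z_q)$. Fix this $q$, write $\omega=\omega_q$, and put $L=10\cdot2^q$.

For $A\subseteq Z_q$, let $m(A)$ count the $e\in S_q$ with $\pi_q(e)\subseteq A$. We will choose $A$ and let $E'$ consist of these hyperedges. For $l\le0$ we set $v_l=\pi_{q+l}(v)$. This gives property 1, and property 2 for $l<0$. The links of negative level contribute at most $\omega(A)$ to the weight.

Each set $\pi_q(e)$, for $e\in S_q$, is either one inactive element or a set of active elements. Suppose that some inactive $s$ has $m(\{s\})>0$ and $m(\{s\})\ge(D/11)\,\omega(s)$. Then we take $A=\{s\}$, make $s$ the root, and are done. Otherwise the set $A^*$ of active elements is nonempty and satisfies $m(A^*)\ge(D/11)\,\omega(A^*)$.

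**Choosing a growing piece.** Put $g=9p+1$ and $\Psi(x)=x-\frac12x^{1-1/g}$. For $x\ge1$ we have $x/2\le\Psi(x)\le x$. Choose a nonempty $A\subseteq A^*$ maximizing $m(A)/\Psi(\omega(A))$, and put $a=\omega(A)$. Then $|E'|=m(A)\ge Da/22$.

Call two elements of $A$ *adjacent* if both belong to $\pi_q(e)$ for some $e\in E'$. Let $Y\subseteq A$ be nonempty with $y:=\omega(Y)\le a/2$. Let $Y^+$ consist of $Y$ and its neighbors, and put $y^+=\omega(Y^+)$.

Every $\pi_q(e)$ with $e\in E'$ lies in $Y^+$ or in $A\setminus Y$. The maximality of $A$ gives $\Psi(a)\le\Psi(y^+)+\Psi(a-y)$. By concavity and $a-y\ge y$,
$$y^+-y\ge\tfrac12\big(y^{1-1/g}+(a-y)^{1-1/g}-a^{1-1/g}\big)\ge\frac{y^{1-1/g}}{2g}.$$
Since $(1+u)^{1/g}\ge1+u/(2g)$ on $[0,1]$, it follows that $(y^+)^{1/g}\ge y^{1/g}+1/(4g^2)$.

Thus a ball of integer radius $R$ in the adjacency graph has $\omega$-weight either greater than $a/2$ or at least $(R/4g^2)^g$. In particular, the adjacency graph is connected.

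**The upper levels.** Put $A_0=A$. Let $A_{l+1}$ be a maximal subset of $A_l$ whose elements are more than $2^{l+1}$ steps apart in the adjacency graph. Choose parents within $2^{l+1}$ steps as before, and let $v_l\in A_l$ be the ancestor of $v_0$. One step has $\rho$-length at most $5\cdot2^q$, so property 2 holds for $l\ge0$.

For $l\ge1$, the balls of radius $2^{l-1}$ around the elements of $A_l$ are disjoint, and at most one has weight above $a/2$. Therefore
$$N_l\le|A_l|-1\le Ca\,2^{-gl}.$$
Also $N_0\le|A|\le a$. Since $g=9p+1$, the hierarchy has weight at most $Ca\le C|E'|/D$. ∎

## 6 General Sparsification of Hypergraphs

We now prove Theorems 1.1 and 1.3. First we combine the last two sections.

**Lemma 6.1.** *For $0<\eta\le1$, an $\eta$-shattered set $S$ of hyperedges of size at most $r$ on $n$ vertices has $|S|\le C\kappa n\Gamma(\eta)$.*

*Proof.* Assume $S\neq\emptyset$, and take $E'$, $L$ and the hierarchy from Lemma 5.1. By Minkowski's inequality, each mixture in Definition 2.1 satisfies
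$$\Big(\int\|x_u-x_v\|^p\,d\mu\Big)^{1/p}\le\rho(u,v).$$
After we divide all maps by $L$, these mixtures are $1$-tame for $E'$. They satisfy the hypothesis of Theorem 4.1 with margin $20^{-p}\eta$. Hence $|E'|\le C\kappa\Gamma(\eta)\cdot n|E'|/|S|$. ∎

### 6.1 Construction

**Lemma 6.2.** *There is a constant $C_2$ with the following property. Let $0<\zeta\le1/2$, and let $G$ have $m\ge C_2\kappa n\Gamma(\zeta)$ hyperedges. Then $G$ has a $(p,k,\zeta)$-sparsifier of size at most $(1-1/200)m$.*

*Proof.* Let $\mathcal A\subseteq\mathbb R_{\ge0}^E$ be the convex hull of the vectors $(w_e\operatorname{diam}_e(x)^p)_{e\in E}$ with $Q_{G,p}(x)\le m$. This set is compact and contains $0$. Each of its elements has coordinate sum at most $m$, and equals $(w_ea_e(\mu))_e$ for some mixture $\mu$. Put $\|s\|_*=\max_{a\in\mathcal A}|\langle s,a\rangle|$.

For $\sigma\in\{\pm1\}^E$, let $s^\sigma$ maximize
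$$\langle\sigma,s\rangle-\|s\|_*/\zeta\qquad\text{over }s\in[-1,1]^E .$$
Comparison with $s=0$ gives $\|s^\sigma\|_*\le\zeta m$. By homogeneity, both weightings $w_e(1\pm s_e^\sigma)$ are $(p,k,\zeta)$-sparsifiers. If some $s^\sigma$ has at least $m/100$ coordinates in $\{\pm1\}$, one of these two weightings proves the lemma. Suppose that this never happens.

Every subgradient of $\|\cdot\|_*$ belongs to $\operatorname{conv}(\mathcal A\cup-\mathcal A)\subseteq\mathcal A-\mathcal A$. The optimality conditions therefore give $a^\sigma,b^\sigma\in\mathcal A$ with
$$a_e^\sigma-b_e^\sigma=\zeta\sigma_e\qquad\text{whenever }|s_e^\sigma|<1 .$$
Let $J_\sigma$ be the set of $e$ with $|s_e^\sigma|=1$, or $a_e^\sigma>200$, or $b_e^\sigma>200$. Then $|J_\sigma|\le m/50$.

There are at most $2^{0.15m}$ subsets of $E$ of size at most $m/50$. Some $J$ thus equals $J_\sigma$ for at least $2^{0.85m}$ sign vectors. Their restrictions to $E\setminus J$ form at least $2^{0.83m}$ patterns, whereas $\sum_{i\le m/4}\binom mi\le2^{0.82m}$. By the Sauer–Shelah lemma (Theorem A.5), all sign patterns occur on some $S\subseteq E\setminus J$ with $|S|>m/4$.

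With lengths $\ell_e=(200/w_e)^{1/p}$, the set $S$ is $(\zeta/200)$-shattered. For large $C_2$, this contradicts Lemma 6.1. ∎

### 6.2 Correctness

*Proof of Theorems 1.1 and 1.3.* Put $\zeta_i=2^{-i}\epsilon/C_3$ and $M_i=C_2\kappa n\Gamma(\zeta_i)$ for $i\ge0$, where $C_3\geq1$ is chosen below. Start with $i$ so large that $|E|\le M_{i+1}$, and decrease $i$ to $0$. In phase $i$, apply Lemma 6.2 with $\zeta=\zeta_i$ until at most $M_i$ hyperedges remain.

Since $M_{i+1}\le CM_i$, each phase uses at most $C_4$ applications, where $C_4$ does not depend on $C_3$. The relative errors of all applications sum to at most $2C_4\epsilon/C_3$. For large $C_3$, their composition is a $(p,k,\epsilon)$-sparsifier. Its size is at most $M_0\le C\kappa n\Gamma(\epsilon)$. ∎

## 7 Lower Bounds

We prove Theorem 1.2. For $k=1$, the test maps are of the kind used in [BSS12, Proposition 4.2]. The new ingredient is a gadget in which one vertex controls $\Omega(\kappa)$ hyperedges.

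### 7.1 The Gadget

**Lemma 7.1.** *Let $0<\gamma\le1$ and $M=\max\{1,\lfloor\kappa/24\rfloor\}$. There are a set $R\subset\mathbb R^k$ of at most $r-1$ points, distinct nonempty subsets $R_1,\dots,R_M\subseteq R$, and points $z_\tau$ of norm $\gamma$ for $\tau\in\{0,1\}^M$, such that*
$$\operatorname{diam}(\{z_\tau\}\cup R_j)^p=\alpha+\Delta\tau_j\qquad\text{for all }\tau\text{ and }j .$$
*Here $\alpha$ and $\Delta$ do not depend on $\tau$ or $j$, and they satisfy $\Delta\ge\gamma/2$ and $\alpha+\Delta\le2^p$.*

*Proof.* If $\kappa<24$, work on a line, with $R=R_1=\{1\}$, $z_0=\gamma$ and $z_1=-\gamma$.

Otherwise $M\le(k-1)/12$ and $2^M+2\le r$. There are unit vectors $\theta_\tau\in\mathbb R^{k-1}$ with $\langle\theta_\tau,\theta_{\tau'}\rangle\le1/2$ for $\tau\ne\tau'$. Indeed, independent normalized sign vectors fail with probability at most $4^Me^{-(k-1)/8}<1$.

Let $R$ consist of the points $(1,\theta_\tau/2)$ and the anchor $(\sqrt{5/4+\gamma/2},\,0)$. Let $R_j$ consist of the anchor and the points $(1,\theta_\tau/2)$ with $\tau_j=1$. Put $z_\tau=(0,-\gamma\theta_\tau)$.

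The set $R$ has diameter at most $1$. The squared distance from $z_\tau$ to the anchor is $5/4+\gamma^2+\gamma/2$. Its squared distance to $(1,\theta_{\tau'}/2)$ is $5/4+\gamma^2+\gamma\langle\theta_\tau,\theta_{\tau'}\rangle$. Hence
$$\operatorname{diam}(\{z_\tau\}\cup R_j)^2=\tfrac54+\gamma^2+\tfrac\gamma2(1+\tau_j)\in[1,4].$$
Raising this to the power $p/2\ge1$ proves the lemma. ∎

### 7.2 Construction

*Proof of Theorem 1.2.* Put $\gamma=2^{p+4}\epsilon\le1$ and $d=\lfloor\gamma^{-p}\rfloor$. Take $d$ disjoint copies of the set $R$ as vertices. They number at most $r\gamma^{-p}\le n/2$. Call the remaining $n'\ge n/2$ vertices *data vertices*.

For each data vertex $v$, each copy $i$ and each $j\le M$, add a unit-weight hyperedge $e(v,i,j)$ consisting of $v$ and the $i$-th copy of $R_j$. The rank is at most $r$.

Let $\widetilde w$ be the weights of a $(p,k,\epsilon)$-sparsifier, with $\widetilde w_e=0$ on deleted hyperedges. Put $s_e=\widetilde w_e-1$, and fix $i$.

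Define two maps $x$ and $x'$. Both place the $i$-th copy of $R$ as in Lemma 7.1, and all other copies at the origin. The map $x$ sends $v$ to $z_\tau$, where $\tau_j=\mathbf 1[s_{e(v,i,j)}>0]$. The map $x'$ uses the complementary string.

Every hyperedge of another copy has diameter $\gamma$ under both maps. Each map therefore has energy at most $n'M(2^p+d\gamma^p)\le n'M(2^p+1)$. Subtracting the two sparsifier guarantees gives
$$\Delta\sum_{v,j}|s_{e(v,i,j)}|=\sum_es_e\big(\operatorname{diam}_e(x)^p-\operatorname{diam}_e(x')^p\big)\le2\epsilon\,n'M(2^p+1).$$
Since $\Delta\ge2^{p+3}\epsilon$, we get $\sum_{v,j}|s_{e(v,i,j)}|\le n'M/2$.

A deleted hyperedge has $|s_e|=1$, so at least half of the hyperedges of copy $i$ survive. This holds for every $i$. The sparsifier thus has at least $n'dM/2\ge c\,n\kappa\epsilon^{-p}$ hyperedges. ∎

## A Technical Lemmas

The first lemma is a version of the information bound of Russo and Zou [RZ16].

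**Lemma A.1.** *Let $\sigma$ be uniform in $\{\pm1\}^m$, let $P$ be independent of $\sigma$, and let $W$ be a discrete random variable with entropy at most $H$ nats. If $g\in\mathbb R^m$ is a function of $(W,P)$, then $|\mathbb E\langle\sigma,g\rangle|\le\sqrt{2H\,\mathbb E\|g\|^2}$.*

*Proof.* Put $\bar\sigma=\mathbb E[\sigma\mid W,P]$. Pinsker's inequality and the independence of the signs give
$$\mathbb E\|\bar\sigma\|^2\le2\sum_eI(\sigma_e;W,P)\le2I(\sigma;W,P)\le2H .$$
Apply Cauchy–Schwarz to $\mathbb E\langle\sigma,g\rangle=\mathbb E\langle\bar\sigma,g\rangle$. ∎

**Lemma A.2** (Johnson–Lindenstrauss; see [Ver18, Section 5.3]). *Let $P$ be $\sqrt{K'/k'}$ times the first $k'$ rows of a uniformly random orthogonal $K'\times K'$ matrix. Fix $s>0$ and a subspace of dimension at most two. With probability at least $1-Ce^{-cs^2k'}$, every $z$ in the subspace satisfies $\big|\|Pz\|-\|z\|\big|\le s\|z\|$. The constants are absolute.*

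The statement for a plane follows from the usual one for a single vector by polarization.

**Theorem A.3** (Mecke equation [LP17, Theorem 4.1]). *For a Poisson process $\Pi$ with $\sigma$-finite intensity $\nu$ and a measurable $g\ge0$,*
$$\mathbb E\sum_{y\in\Pi}g(y,\Pi)=\int\mathbb E\,g(y,\Pi\cup\{y\})\,d\nu(y).$$

**Lemma A.4.** *Suppose that a linear map $P$ preserves norms within $1\pm\xi$ on a subspace, where $\xi\le1/2$. Then $z\mapsto\|z\|-\|Pz\|$ is $8\xi$-Lipschitz on that subspace.*

*Proof.* On the subspace, write $\|Pz\|^2=\langle z,Az\rangle$ with $A$ symmetric and $\|A-\mathrm{Id}\|\le3\xi$. At $z\ne0$ the gradient is $z/\|z\|-Az/\|Pz\|$. Its norm is at most
$$\frac{\big|\|Pz\|-\|z\|\big|+\|(A-\mathrm{Id})z\|}{\|Pz\|}\le8\xi .\qquad∎$$

**Theorem A.5** (Sauer–Shelah). *If a family of sign vectors on at most $m$ coordinates has more than $\sum_{i\le d}\binom mi$ members, then it realizes every sign pattern on some set of more than $d$ coordinates.*
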